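\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\GL{{\rm GL}}
\def\Cl{{\rm Cl}}
\def\Sel{{\rm Sel}}
\def\Aut{{\rm Aut}}
\def\Hom{{\rm Hom}}
\def\Stab{{\rm Stab}}
\def\Disc{{\rm Disc}}
\def\Vol{{\rm Vol}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\begin{document}

\title{Class numbers prime to $3$ for imaginary quadratic fields\\ with at most two ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that infinitely many imaginary quadratic fields are ramified at no more than two primes and have class number prime to $3$. For large $X$, at least $0.35\,X/\log X$ such fields have absolute discriminant at most $X$. The result persists in arithmetic progressions, and we can also make the class numbers of $\Q(\sqrt{m})$ and $\Q(\sqrt{-m})$ prime to $3$ simultaneously, with $m$ having at most two prime factors.

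These are cases of a theorem on Selmer groups of quadratic twists of $\Z/3\Z$. It also implies that $y^2=x^3-m$ has no rational solutions for infinitely many $m$ with at most two prime factors, and that every elliptic curve over $\Q$ with a rational $3$-isogeny has infinitely many rank zero twists by integers with at most two prime factors.
\end{abstract}

\section{Introduction}

Write $\Cl(d)$ for the class group of $\Q(\sqrt d)$ and $h(d)$ for its order. The basic statistical fact about the $3$-part of $\Cl(d)$ is due to Davenport and Heilbronn~\cite{DH}.

\begin{theorem}\label{dh}
Order quadratic fields by absolute discriminant. Then $|\Cl(d)[3]|$ has mean value $2$ over the imaginary fields and $4/3$ over the real fields.
\end{theorem}

A nontrivial $3$-group has at least three elements. It follows that $3\nmid h(d)$ for at least half of all imaginary quadratic fields, and for at least five sixths of the real ones. The same is true under finitely many local conditions \cite{NH,BV}.

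By genus theory, the fields whose class groups have small $2$-rank are those with few ramified primes. These fields have density zero, so Theorem~\ref{dh} says nothing about them. Belabas~\cite{Belabas} and Belabas and Fouvry~\cite{BF} studied them by sieving the discriminants of binary cubic forms. In the real case, this work shows that $3\nmid h(p)$ for a positive proportion of primes $p\equiv1\pmod 4$. In the imaginary case, it produces fields with $3\nmid h(d)$ and a bounded number of ramified primes. Whether $3\nmid h(-p)$ for infinitely many primes $p\equiv 3\pmod 4$ is, to our knowledge, still open.

The parity problem of sieve theory explains the difference between the two cases. The mean value $2$ is what one would see if $|\Cl(-m)[3]|$ were equal to $3$ whenever $m$ has an odd number of prime factors, and to $1$ otherwise. One would also see it with ``even'' in place of ``odd''. Information about arithmetic progressions is not expected to exclude either possibility. From such information one can therefore hope at best for a statement, like Chen's theorem, that allows both one and two prime factors.

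We do not settle the case of primes. Our first theorem is this Chen-type statement.

\begin{theorem}\label{main}
For all sufficiently large $X$, there are at least $0.35\,X/\log X$ imaginary quadratic fields of absolute discriminant at most $X$ that are ramified at no more than two primes and have class number prime to $3$.
\end{theorem}

Local conditions may be imposed as well. Call a squarefree integer $m>1$ an {\it almost prime} if it has at most two prime factors, and set
\begin{equation}\label{kappa}
\kappa:=\log 3+16\log\frac43-3=2.7015\ldots.
\end{equation}

\begin{theorem}\label{progressions}
Let $d_0$ be a squarefree integer, and let $a$ and $q$ be coprime positive integers.
\begin{itemize}
\item[{\rm (a)}] If $d_0<0$, then the number of almost primes $m\leq X$ with $m\equiv a\pmod q$ and $3\nmid h(d_0m)$ is at least $(\kappa-2+o(1))X/(\varphi(q)\log X)$.
\item[{\rm (b)}] If $d_0>0$, then the primes $p$ with $3\nmid h(d_0p)$ have lower density at least $1/3$ among the primes $p\equiv a\pmod q$.
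\end{itemize}
\end{theorem}

Because $\kappa$ is slightly larger than $8/3$, we can treat a real and an imaginary field together.

\begin{theorem}\label{both}
For all sufficiently large $X$, at least $0.03\,X/\log X$ almost primes $m\leq X$ satisfy $3\nmid h(m)h(-m)$.
\end{theorem}

We turn to elliptic curves. Theorem~\ref{progressions} and a classical criterion of Fueter give:

\begin{corollary}\label{mordell}
There are $\gg X/\log X$ almost primes $m\leq X$ for which $y^2=x^3-m$ has no solution in rational numbers.
\end{corollary}

For quadratic twists $E_d$ of an elliptic curve $E/\Q$, Hoffstein and Luo~\cite{HL} obtained rank zero for infinitely many $d$ with a small bounded number of prime factors. Ono and Skinner~\cite{OS} obtained prime twists of rank zero for many individual curves. We prove the following for all curves with a $3$-isogeny.

\begin{theorem}\label{twists}
Let $E$ be an elliptic curve over $\Q$ with a rational $3$-isogeny.
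\begin{itemize}
\item[{\rm (a)}] There is a sign $s$ such that $E_{sm}$ has trivial $3$-Selmer group, and hence rank zero, for $\gg_E X/\log X$ almost primes $m\leq X$.
\item[{\rm (b)}] There is a sign $s$ such that the $3^\infty$-Selmer group of $E_{sp}$ has corank one for a positive proportion of primes $p$.
\end{itemize}
\end{theorem}

All of these results come from a single theorem, for which we need some notation. Fix a positive multiple $q$ of $24$ and an integer $a$ prime to $q$. Let $S$ be the set of primes dividing $q$, and let $\cM$ be the set of squarefree integers $m>1$ with $m\equiv a\pmod q$. Let $d_0$ be a squarefree divisor of $q$, of either sign. For $m\in\cM$, let $M_m$ be the group $\F_3$, with Galois action given by the quadratic character of $\Q(\sqrt{d_0m})$. For $v\in S\cup\{\infty\}$, the restriction of $M_m$ to $\Q_v$ does not depend on $m$, and we denote it simply by $M$.

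Choose a subgroup $\cL_p\subset H^1(\Q_p,M)$ for each $p\in S$. Let $\Sel(m)$ be the group of classes in $H^1(\Q,M_m)$ that lie in $\cL_p$ for all $p\in S$ and are unramified at all other primes. We call $\Sel$ a {\it Selmer family} on $\cM$, and we define its {\it ratio} to be
\begin{equation}\label{ratio}
c:=\frac1{|H^0(\R,M)|}\prod_{p\in S}\frac{|\cL_p|}{|H^0(\Q_p,M)|}.
\end{equation}
Class groups give $c=1$ in the imaginary case and $c=1/3$ in the real case. For a $3$-isogeny, $c$ is the global Selmer ratio studied in \cite{BES,BKLS}, where the mean size of the Selmer group over all twists of ratio $c$ is shown to be $1+c$.

\begin{theorem}\label{selmer}
Let $\cM$ be as above.
\begin{itemize}
\item[{\rm (a)}] Let $\Sel_1,\ldots,\Sel_k$ be Selmer families on $\cM$ with ratios $c_1,\ldots,c_k$. The number of almost primes $m\leq X$ in $\cM$ with $\Sel_1(m)=\cdots=\Sel_k(m)=0$ is at least
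\[
\bigl(\kappa-2(c_1+\cdots+c_k)+o(1)\bigr)\frac{X}{\varphi(q)\log X}.
\]
\item[{\rm (b)}] If $\Sel$ has ratio $c$, then the mean of $|\Sel(p)|$ over the primes $p\leq X$ in $\cM$ is at most $1+4c+o(1)$.
\end{itemize}
\end{theorem}

We close with an outline of the proof. As in \cite{Belabas,BF}, we use an upper bound sieve to show that there are too few cubic fields to account for all the integers under consideration. We weight each $m$ by a Selberg square $w(m)$ of level just below $X^{1/2}$. Measured in units of the number of primes in $\cM$, the integers with $\Sel(m)\neq0$ then have total weight at most $2c$. When $c=1$, this exceeds the total weight $1$ of the primes. However, the primes and the products of two primes together have weight $\kappa>2$. No lower bound for cubic fields is needed at any point.

In Section~2, we attach binary cubic forms to Selmer elements and compute the relevant local densities. In Section~3, we count these forms with sieve weights. The level of distribution $1/2$ used there is due to Taniguchi and Thorne~\cite{TT} for forms, and to Bhargava, Taniguchi, and Thorne~\cite{BTT} for fields; we include a short proof of the version that we need. In Section~4, we compare the two weighted sums and prove Theorem~\ref{selmer}. The use of the weight that a Selberg square gives to numbers with few prime factors goes back to Selberg~\cite{Selberg}; see also~\cite{HB}. Sections~5 and~6 contain the applications to class groups and elliptic curves.

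\section{Selmer elements and binary cubic forms}

In this section we fix a Selmer family, and describe a set of binary cubic forms that accounts for all of its nonzero elements.

\subsection{Cubic algebras}

Let $k$ be $\Q$ or $\Q_p$, and let $\chi$ be the quadratic character of $G_k$ attached to $d\in k^\times$. Since $S_3=\F_3\rtimes\{\pm1\}$, a cocycle with values in $\F_3(\chi)$ is the same as a homomorphism $G_k\to S_3$ of sign $\chi$. Two such homomorphisms are conjugate exactly when their cohomology classes agree up to sign. Thus $H^1(k,\F_3(\chi))/\pm1$ is in bijection with the set of isomorphism classes of \'etale cubic $k$-algebras with discriminant in $d\,k^{\times2}$.

For $p\in S$, let $\Sigma_p$ be the set of cubic $\Q_p$-algebras corresponding to $\cL_p$. For unramified local conditions, the following mass formula is computed in \cite[\S5.4]{BV}.

\begin{lemma}\label{mass}
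We have $\displaystyle\sum_{F_p\in\Sigma_p}\frac{2}{|\Aut(F_p)|}=\frac{|\cL_p|}{|H^0(\Q_p,M)|}$.
\end{lemma}

\begin{proof}
There are $3/|H^0(\Q_p,M)|$ coboundaries, so there are $3|\cL_p|/|H^0(\Q_p,M)|$ cocycles with class in $\cL_p$. Each $F_p\in\Sigma_p$ arises from $6/|\Aut(F_p)|$ of them.
\end{proof}

Let $\epsilon$ be the sign of $d_0$, and let $\Disc_p(F_p)$ be the discriminant of $F_p$ as a power of $p$. For ${\bf F}=(F_p)\in\prod_{p\in S}\Sigma_p$, put
\[
C({\bf F}):=\epsilon\prod_{p\in S}\Disc_p(F_p).
\]
Comparing signs and valuations shows that $C({\bf F})/d_0$ is a rational square.

\begin{lemma}\label{fields}
For $m\in\cM$, the pairs $\pm\xi$ of nonzero elements of $\Sel(m)$ give pairwise non-isomorphic non-Galois cubic fields $F$. Each of these satisfies ${\bf F}:=(F\otimes\Q_p)_{p\in S}\in\prod_{p\in S}\Sigma_p$ and $\Disc(F)=C({\bf F})\,m$.
\end{lemma}

\begin{proof}
Both $\xi$ and the character of $M_m$ are nontrivial, so the associated homomorphism onto $S_3$ is surjective. If $p\notin S$, then $\xi$ vanishes on the inertia group at $p$. The image of that group is therefore generated by a transposition if $p\mid m$, and is trivial otherwise. As $p$ is odd, this gives $v_p(\Disc(F))=v_p(m)$. Finally, $\Disc(F)$ has the sign of $d_0m$.
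\end{proof}

\subsection{Local densities}

Let $V$ be the space of binary cubic forms $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$. We let $\GL_2$ act by $(\gamma f)(x,y)=\det(\gamma)^{-1}f((x,y)\gamma)$, so that $\Disc(\gamma f)=\det(\gamma)^2\Disc(f)$. For $A=\Z$ or $\Z_p$, the orbits of $\GL_2(A)$ on $V(A)$ correspond bijectively to cubic rings over $A$. This correspondence preserves discriminants and identifies stabilizers with automorphism groups \cite{DF,GGS}. By \cite[Lem.~32]{BST}, the orbit in $V(\Z_p)$ attached to the maximal order of $F_p$ has measure
\begin{equation}\label{orbit}
\frac{(1-p^{-1})(1-p^{-2})}{\Disc_p(F_p)\,|\Aut(F_p)|}.
\end{equation}

Given ${\bf F}$, let $U({\bf F})$ be the set of $f\in V(\Z)$ that lie in this orbit for each $p\in S$ and satisfy $\Disc(f)/C({\bf F})\equiv a\pmod q$. This set is $\GL_2(\Z)$-invariant and is defined by congruences modulo a power of $q$.

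\begin{lemma}\label{density}
The density of $U({\bf F})$ in $V(\Z)$ is
\[
\frac{2}{|C({\bf F})|\,\varphi(q)}\prod_{p\in S}\frac{2(1-p^{-1})(1-p^{-2})}{|\Aut(F_p)|}.
\]
\end{lemma}

\begin{proof}
Let $p^e\,\|\,q$. On the orbit attached to $F_p$, the function $\Disc(f)/C({\bf F})$ is equidistributed in a single coset of $\Z_p^{\times2}$ in $\Z_p^\times$. This is the coset of $a$, because $\Disc(f)\in d_0a\,\Q_p^{\times2}$ and $C({\bf F})/d_0$ is a square. Since $8\mid q$, we have $1+p^e\Z_p\subset\Z_p^{\times2}$. The congruence modulo $p^e$ therefore cuts out a proportion $[\Z_p^\times:\Z_p^{\times2}]/\varphi(p^e)$ of the orbit. The index is $2$ for odd $p$ and $4$ for $p=2$. Now apply (\ref{orbit}).
\end{proof}

\section{Counting binary cubic forms with sieve weights}

\subsection{Forms with discriminant divisible by $d$}

For squarefree $d$ prime to $6$, define
\[
\Psi_d(\xi):=\frac1{d^4}\sum_{\substack{f\in V(\Z/d\Z)\\ \Disc(f)=0}}e^{2\pi i\langle\xi,f\rangle/d}\qquad(\xi\in\Z^4),
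\]
where $\langle\xi,f\rangle=\sum_j\xi_jf_j$. The condition $\Disc(f)=0$ is invariant under scaling, so $\Psi_d=\prod_{p\mid d}\Psi_p$. We write $\nu(d):=\Psi_d(0)$, and we attach to $\xi$ the form
\[
\xi^\flat:=\xi_0x^3+3\xi_1x^2y+3\xi_2xy^2+\xi_3y^3.
\]
The following evaluation is due to Mori~\cite{Mori}; see also \cite{TT}.

\begin{lemma}\label{fourier}
Let $p\geq5$ be prime. Then $1-\nu(p)=(1-p^{-1})(1-p^{-2})$. If $p\nmid\xi$, then
\[
\Psi_p(\xi)=\begin{cases}p^{-2}-p^{-3}&\mbox{if }p\mid\Disc(\xi^\flat),\\ -p^{-3}&\mbox{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
For each of the $p+1$ linear forms $\ell=ux+vy$ over $\F_p$ up to scaling, let $V_\ell$ be the plane of cubic forms divisible by $\ell^2$. A nonzero form of discriminant zero lies in exactly one $V_\ell$. The characteristic function of $\{\Disc=0\}$ is thus $\sum_\ell1_{V_\ell}-p\cdot1_{\{0\}}$, and so
\[
\Psi_p(\xi)=p^{-2}\,\#\{\ell:\xi\perp V_\ell\}-p^{-3}.
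\]
Taking $\xi=0$ gives the value of $\nu(p)$. Differentiating the identity $\langle\xi,\ell^3\rangle=\xi^\flat(u,v)$ shows that $\xi\perp V_\ell$ if and only if $(u:v)$ is a multiple root of $\xi^\flat$. This gives the remaining values.
\end{proof}

\begin{lemma}\label{dualsum}
For $D,Z\geq1$ and $\varepsilon>0$, we have
\[
\sum_{D/2<d\leq D}\ \sum_{0<|\xi|\leq Z}|\Psi_d(\xi)|\ll_\varepsilon(DZ)^\varepsilon\Bigl(\frac{Z^4}{D^2}+\frac{Z^2}{D}\Bigr),
\]
where $d$ runs over squarefree integers prime to $6$.
\end{lemma}

\begin{proof}
Let $e$ be the greatest common divisor of $d$ and the coordinates of $\xi$, and write $d=ed_1$ and $\xi=e\zeta$. By Lemma~\ref{fourier} and the bound $\nu(p)\leq2/p$,
\[
|\Psi_d(\xi)|\leq\tau(d)\,d^{-3}e^2\gcd(d_1,\Disc(\zeta^\flat)),
\]
where $\tau$ is the divisor function. Fix $e\leq Z$. There are $O((Z/e)^4)$ vectors $\zeta$ with $\Disc(\zeta^\flat)\neq0$. For each, the sum of the gcd over $d_1\leq D/e$ is $O(Z^\varepsilon D/e)$.

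If $\Disc(\zeta^\flat)=0$, then that sum is at most $(D/e)^2$. In this case $\zeta^\flat=\ell_1^2\ell_2$ for nonzero integral linear forms with $|\ell_1|^2|\ell_2|\ll Z/e$. The number of such $\zeta$ is $\ll\sum_{\ell_1}(Z/e)^2|\ell_1|^{-4}\ll(Z/e)^2$. The whole sum is therefore
\[
\ll\frac{(DZ)^\varepsilon}{D^3}\sum_{e\geq1}e^2\Bigl(\frac{Z^4D}{e^5}+\frac{Z^2D^2}{e^4}\Bigr),
\]
which is the stated bound.
\end{proof}

\subsection{The weighted count}

Put $\Gamma=\GL_2(\Z)$, and let $V^\epsilon$ be the set of real forms whose discriminant has sign $\epsilon$. Set $n_+=6$ and $n_-=2$. We use Davenport's volume computation (\cite{Davenport}; see also \cite[\S5]{BST}):
\begin{equation}\label{volume}
\Vol\bigl(\Gamma\backslash\{f\in V^\epsilon:|\Disc(f)|\leq Y\}\bigr)=\frac{\pi^2}{12n_\epsilon}\,Y.
\end{equation}

\begin{proposition}\label{count}
Fix $0<\sigma<1/4$ and a nonnegative function $\psi\in C_c^\infty(0,\infty)$. Fix a $\Gamma$-invariant set $U\subset V(\Z)$ of density $\delta(U)$, defined by congruences modulo a power of $q$. Let $\lambda_d\in[-1,1]$ be supported on squarefree $d\leq Y^{1/4-\sigma}$ prime to $q$, and put
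\[
w(k):=\Bigl(\sum_{d\mid k}\lambda_d\Bigr)^2,\qquad Q:=\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}\,\nu([d_1,d_2]).
\]
Then, summing over the $\Gamma$-orbits of irreducible forms in $U\cap V^\epsilon$, we have
\[
\sum_{f}\frac{w(\Disc(f))}{|\Stab_\Gamma(f)|}\,\psi\Bigl(\frac{|\Disc(f)|}Y\Bigr)\leq\frac{\pi^2}{12n_\epsilon}\,\delta(U)\,Q\,Y\int_0^\infty\psi+O(Y^{1-\sigma/8}),
\]
uniformly in the $\lambda_d$.
\end{proposition}

\begin{proof}
We use a smooth form of Bhargava's averaging method (cf.\ \cite[\S5]{BST}). The group $G=\{g\in\GL_2(\R):\det g=\pm1\}$ acts properly on $V^\epsilon$, and its orbits are the level sets of $\Disc$. Choose a nonnegative function in $C_c^\infty(V^\epsilon)$ with positive integral over every orbit on which $|\Disc|$ lies in the support of $\psi$. Multiplying it by a suitable smooth function of $\Disc$, we obtain a nonnegative $\Phi\in C_c^\infty(V^\epsilon)$ with
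\[
\int_G\Phi(g^{-1}f)\,dg=\psi(|\Disc(f)|)\qquad(f\in V^\epsilon).
\]
Let $H=Y^{1/4}$. By unfolding, the sum in the proposition equals
\begin{equation}\label{unfold}
\int_{\Gamma\backslash G}\ \sum_{\substack{f\in U\\ f\ {\rm irreducible}}}w(\Disc(f))\,\Phi(g^{-1}f/H)\,dg.
\end{equation}
The group $\Gamma$ acts freely on $V^\epsilon$ outside a null set. Unfolding again and using (\ref{volume}), we find
\begin{equation}\label{const}
\Vol(\Gamma\backslash G)\int_{V(\R)}\Phi=\int_{\Gamma\backslash V^\epsilon}\psi(|\Disc(f)|)\,df=\frac{\pi^2}{12n_\epsilon}\int_0^\infty\psi.
\end{equation}

Each element of the usual fundamental domain for $\Gamma\backslash G$ can be written as $g={\rm diag}(t^{-1},t)\,g_0$, with $t\gg1$ and $g_0$ in a fixed compact set. The part with $t>T$ has measure $O(T^{-2})$. The forms contributing to (\ref{unfold}) at $g$ satisfy
\[
f_0\ll Ht^{-3},\qquad f_1\ll Ht^{-1},\qquad f_2\ll Ht,\qquad f_3\ll Ht^3.
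\]
An irreducible form has $f_0\neq0$. Hence the inner sum is empty unless $t^3\ll H$, and in that case it has $O(Y)$ terms. Put $\eta=\sigma/8$. Since $w(k)\leq\tau(|k|)^2$, the range $t>Y^\eta$ contributes $O(Y^{1-2\eta+\varepsilon})$.

Now suppose that $t\leq Y^\eta$. As $w\geq0$, we may discard the condition of irreducibility. Expanding $w$ expresses the inner sum in terms of
\[
N_d:=\sum_{f\in U,\ d\mid\Disc(f)}\Phi(g^{-1}f/H),\qquad d=[d_1,d_2]\leq Y^{1/2-2\sigma},
\]
where each $d$ arises from $O(Y^\varepsilon)$ pairs. Let $N$ be the modulus defining $U$. By the Chinese remainder theorem, the Fourier coefficient at $\xi$ of the characteristic function of $\{f\in U:d\mid\Disc(f)\}$ modulo $Nd$ has absolute value at most $|\Psi_d(\xi)|$. At $\xi=0$ it equals $\delta(U)\nu(d)$. Poisson summation therefore gives
\[
\Bigl|N_d-\delta(U)\nu(d)\,Y\!\int\Phi\Bigr|\leq Y\sum_{\xi\neq0}|\Psi_d(\xi)|\,\Bigl|\widehat\Phi\Bigl(\frac{H\,g^T\xi}{Nd}\Bigr)\Bigr|,
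\]
where $g^T$ is the transpose of the action of $g$ on $V(\R)$.

Consider $d$ in a dyadic range $D/2<d\leq D$ with $D\leq Y^{1/2-2\sigma}$, and put $Z=DY^{4\eta}/H$. We have $|g^T\xi|\gg Y^{-3\eta}|\xi|$, so the argument of $\widehat\Phi$ has size $\gg Y^\eta|\xi|/Z$. By the rapid decay of $\widehat\Phi$, the terms with $|\xi|>Z$ contribute $O(1)$ in total. If $Z<1$ there are no other terms. If $Z\geq1$, then by Lemma~\ref{dualsum} the other terms contribute
\[
\ll Y^{1+\varepsilon}\Bigl(\frac{Z^4}{D^2}+\frac{Z^2}D\Bigr)=Y^\varepsilon\bigl(D^2Y^{16\eta}+DY^{1/2+8\eta}\bigr)\ll Y^{1-\sigma+\varepsilon}.
\]
Thus for $t\leq Y^\eta$ the inner sum in (\ref{unfold}) is at most $\delta(U)QY\int\Phi+O(Y^{1-\sigma+\varepsilon})$. We have $Q\geq0$, since $Q$ is the mean value of $w\circ\Disc$ on $V(\Z)$. So we may extend the integral of the main term to all of $\Gamma\backslash G$, and (\ref{const}) completes the proof.
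\end{proof}

\section{Selmer groups at primes and almost primes (Proof of Theorem~\ref{selmer})}

Fix $0<\rho<1/4$, and put
\[
R:=X^\rho,\qquad P:=\frac{X}{2\varphi(q)\log X},\qquad \cM(X):=\cM\cap(X/2,X].
\]
The number of primes in $\cM(X)$ is $(1+o(1))P$.

\subsection{The choice of weights}

We take Selberg's weights for the density $\nu$. For squarefree $k$ prime to $q$, let $\beta(k)=\prod_{p\mid k}\nu(p)/(1-\nu(p))$, and set
\[
J_d(y):=\sum_{k\leq y,\ (k,dq)=1}\mu(k)^2\beta(k),\qquad J:=J_1.
\]
For squarefree $d\leq R$ prime to $q$, define
\begin{equation}\label{lambda}
\lambda_d:=\mu(d)\,\frac{J_d(R/d)}{J(R)}\prod_{p\mid d}(1-\nu(p))^{-1},
\end{equation}
and let $\lambda_d=0$ for all other $d$. The standard properties of these weights \cite[Ch.~7]{FI} are that $\lambda_1=1$, that $|\lambda_d|\leq1$, and that $Q=1/J(R)$. The function $w$ that they define depends on $q$ and $R$, but not on the Selmer family.

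Since $\beta(p)=1/p+O(1/p^2)$, the summand of $J$ is the convolution of $1/k$ with a function $b$ satisfying $\sum_k|b(k)|k^{1/4}<\infty$. Using Lemma~\ref{fourier}, we deduce that for $y\geq1$,
\begin{equation}\label{J}
J(y)=A\log y+O(1),
\end{equation}
where
\begin{equation}\label{A}
A=\prod_{p\in S}(1-p^{-1})\prod_{p\notin S}\frac{1-p^{-1}}{1-\nu(p)}=\frac{\pi^2}6\prod_{p\in S}(1-p^{-1})(1-p^{-2}).
\end{equation}

\subsection{The weighted number of Selmer elements}

\begin{proposition}\label{cost}
For a Selmer family of ratio $c$, we have
\[
\sum_{m\in\cM(X)}\bigl(|\Sel(m)|-1\bigr)\,w(m)\leq\Bigl(\frac c\rho+o(1)\Bigr)P.
\]
\end{proposition}

\begin{proof}
The left side is twice the sum of $w(m)$ over the cubic fields $F$ of Lemma~\ref{fields}. Consider those fields with a given tuple ${\bf F}$ of completions, and write $C=C({\bf F})$. Their rings of integers give distinct $\Gamma$-orbits of irreducible forms in $U({\bf F})\cap V^\epsilon$, with trivial stabilizers. Every prime factor of $C$ divides $q$, so $w(\Disc(F))=w(m)$.

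Apply Proposition~\ref{count} with $Y=|C|X$ and $\sigma=1/4-\rho$. Take for $\psi$ a majorant of the characteristic function of $[1/2,1]$; its integral can be made arbitrarily close to $1/2$. By (\ref{J}), the fields under consideration have total weight at most
\[
(1+o(1))\,\frac{\pi^2}{12n_\epsilon}\,\delta(U({\bf F}))\,\frac{|C|X}{2A\rho\log X}
=(1+o(1))\,\frac{P}{n_\epsilon\rho}\prod_{p\in S}\frac2{|\Aut(F_p)|},
\]
where the equality follows from Lemma~\ref{density} and (\ref{A}). We now sum over the finitely many ${\bf F}$, using Lemma~\ref{mass}, and multiply by $2$. Since $2/n_\epsilon=1/|H^0(\R,M)|$, the result is $(c/\rho+o(1))P$.
\end{proof}

We imposed no maximality condition on the forms at primes outside $S$. This causes no loss in the main term, because the sieve already acts on every such prime that divides the discriminant.

\subsection{The weighted number of almost primes}

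Define
\[
\kappa(\rho):=1+\int_0^{1/2}\frac{\min(1,\alpha/\rho)^2}{\alpha(1-\alpha)}\,d\alpha.
\]
This function is continuous in $\rho$, and
\[
\kappa(1/4)=1+16\Bigl(\log\frac43-\frac14\Bigr)+\log3=\kappa.
\]

\begin{proposition}\label{gain}
For large $X$, every almost prime $m\in\cM(X)$ satisfies $w(m)\leq1$, with equality if $m$ is prime. Moreover,
\[
\sum_{\substack{m\in\cM(X)\\ m\ {\rm almost\ prime}}}w(m)\geq\bigl(\kappa(\rho)+o(1)\bigr)P.
\]
\end{proposition}

\begin{proof}
The largest prime factor of an almost prime $m\in\cM(X)$ exceeds $\sqrt{X/2}>R$. Hence $w(m)=1$ if $m$ is prime, and $w(m)=(1+\lambda_p)^2$ if $m=pp'$ with $p<p'$. The first assertion follows, as $-1\leq\lambda_p\leq0$. The primes contribute $(1+o(1))P$ to the sum.

Fix a small $\alpha_0>0$, and let $p=X^\alpha$ be a prime with $\alpha_0\leq\alpha\leq1/2-\alpha_0$. If $p>R$, then $\lambda_p=0$. If $p\leq R$, then (\ref{lambda}) and (\ref{J}) give
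\[
-\lambda_p\leq\frac{J(R/p)}{(1-\nu(p))J(R)}=1-\frac\alpha\rho+o(1).
\]
In both cases $1+\lambda_p\geq\min(1,\alpha/\rho)+o(1)$. By the prime number theorem for the modulus $q$, the number of primes $p'$ with $pp'\in\cM(X)$ is
\[
(1+o(1))\frac{P}{p(1-\alpha)},
\]
and all such $p'$ exceed $p$. These estimates are uniform in $p$. Summing over $p$ by Mertens' theorem, we see that the products $pp'$ contribute at least
\[
\Bigl(\int_{\alpha_0}^{1/2-\alpha_0}\frac{\min(1,\alpha/\rho)^2}{\alpha(1-\alpha)}\,d\alpha+o(1)\Bigr)P.
\]
Letting $\alpha_0$ tend to $0$ proves the proposition.
\end{proof}

\subsection{Comparison of the two sums}

We can now prove Theorem~\ref{selmer}. If $\Sel_i(m)\neq0$, then $|\Sel_i(m)|-1\geq2$. So for an almost prime $m\in\cM(X)$, the quantity
\[
w(m)\Bigl(1-\frac12\sum_{i=1}^k\bigl(|\Sel_i(m)|-1\bigr)\Bigr)
\]
is at most $1$, and it is positive only if every $\Sel_i(m)$ vanishes. Sum this quantity over the almost primes in $\cM(X)$. We bound the positive term from below by Proposition~\ref{gain}. We bound the subtracted terms from above by extending their sums to all of $\cM(X)$ and applying Proposition~\ref{cost}. Thus the number of almost primes in $\cM(X)$ at which all $k$ groups vanish is at least
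\[
\Bigl(\kappa(\rho)-\frac{c_1+\cdots+c_k}{2\rho}+o(1)\Bigr)P.
\]
Letting $\rho$ tend to $1/4$ and summing over dyadic intervals gives part (a).

Since $w(p)=1$ for primes $p\in\cM(X)$, Proposition~\ref{cost} also gives
\[
\sum_{\substack{p\in\cM(X)\\ p\ {\rm prime}}}\bigl(|\Sel(p)|-1\bigr)\leq\Bigl(\frac c\rho+o(1)\Bigr)P,
\]
and part (b) follows in the same way. In particular, the primes $p$ with $\Sel(p)=0$ have lower density at least $1-2c$ among the primes in $\cM$.

\begin{remark}{\em
For a single family with $c=1$, we may also require that $m$ have no small prime factor. If we keep only the range $\alpha>4/15$ in Proposition~\ref{gain}, then $\kappa$ is replaced by $1+\log(11/4)$, which is still larger than $2$. So there are $\gg X/\log X$ almost primes $m\leq X$ in $\cM$ with $\Sel(m)=0$ whose prime factors all exceed $m^{4/15}$.
}\end{remark}

\section{Class groups of quadratic fields (Proofs of Theorems~\ref{main}--\ref{both} and Corollary~\ref{mordell})}

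\begin{lemma}\label{classgroup}
Let $\cL_p$ be the unramified subgroup of $H^1(\Q_p,M)$ for every $p\in S$. Then
\[
\Sel(m)\cong\Hom(\Cl(d_0m),\F_3).
\]
The ratio of this family is $1$ if $d_0<0$, and $1/3$ if $d_0>0$.
\end{lemma}

\begin{proof}
Let $K=\Q(\sqrt{d_0m})$. As $[K:\Q]$ is prime to $3$, restriction identifies $H^1(\Q,M_m)$ with the group of characters $G_K\to\F_3$ on which the nontrivial automorphism of $K$ acts by $-1$. For the same reason, a class is unramified at $p$ exactly when its character is unramified above $p$. That automorphism acts on $\Cl(d_0m)$ by inversion, so the first assertion follows from class field theory.

The unramified subgroup has the same order as $H^0(\Q_p,M)$. Only the archimedean factor of (\ref{ratio}) remains, and it has the stated value.
\end{proof}

To prove Theorem~\ref{progressions}, divide the given progression into reduced residue classes modulo $q'=24|d_0|q$. There are $\varphi(q')/\varphi(q)$ of these. Apply Theorem~\ref{selmer} and Lemma~\ref{classgroup} to each class, and add the results.

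Theorem~\ref{main} is the case $d_0=-1$, $a=3$, $q=4$ of Theorem~\ref{progressions}(a). Indeed, $-m$ is then the discriminant of $\Q(\sqrt{-m})$, and $(\kappa-2)/2>0.35$.

For Theorem~\ref{both}, apply Theorem~\ref{selmer}(a) to the two families with $d_0=1$ and $d_0=-1$, in each reduced residue class modulo $24$. Their ratios add up to $4/3$, and $\kappa-8/3>0.03$.

Finally, Fueter~\cite{Fueter} (see also \cite[Ch.~26]{Mordell}) proved that $y^2=x^3+k$ has no rational solution if $k$ is negative and squarefree, $k\equiv2\pmod9$, $k\not\equiv1\pmod4$, and $3\nmid h(k)$. Corollary~\ref{mordell} thus follows from Theorem~\ref{progressions}(a) with $d_0=-1$, $a=25$, and $q=36$.

\begin{example}{\em
The almost primes $61$, $97$, and $133=7\cdot19$ are all congruent to $25$ modulo $36$. We have $h(-97)=h(-133)=4$, so neither $y^2=x^3-97$ nor $y^2=x^3-133$ has a rational solution. On the other hand, $h(-61)=6$, and $8^2=5^3-61$.
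}\end{example}

\section{Quadratic twists of elliptic curves with a $3$-isogeny (Proof of Theorem~\ref{twists})}

Let $\phi:E\to E'$ be a rational $3$-isogeny, with dual $\hat\phi$. Let $S$ consist of $2$, $3$, and the primes of bad reduction of $E$, and put $q=4\prod_{p\in S}p$. Galois acts on $\ker\phi$ by the character of $\Q(\sqrt e)$, for some squarefree divisor $e$ of $q$.

Choose a sign $s$ and a reduced residue class $a$ modulo $q$. For $m\in\cM$, write $d=sm$. The twisted isogeny $\phi_d:E_d\to E'_d$ has kernel $M_m$, with $d_0=se$. Its local conditions are as follows.
\begin{itemize}
\item For $p\in S$, the isogeny $\phi_d$ over $\Q_p$ does not depend on $m$. Hence neither does the image $\cL_p$ of $E'_d(\Q_p)$ in $H^1(\Q_p,M)$.
\item For $p\nmid qm$, the curves have good reduction and $p\neq3$, so the image is the unramified subgroup.
\item For $p\mid m$, both $M_m$ and its Cartier dual $M_m^*$ are ramified at $p$, so $H^1(\Q_p,M_m)=0$.
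\end{itemize}
Thus the groups $\Sel_\phi(E_d)$ form a Selmer family on $\cM$; let $c$ be its ratio. In the same way the groups $\Sel_{\hat\phi}(E'_d)$ form a Selmer family, and local duality shows that its ratio is $1/c$. Neither $M_m$ nor $M_m^*$ has a nonzero rational point. Cassels' formula~\cite{Cassels} therefore reads
\begin{equation}\label{cassels}
|\Sel_\phi(E_d)|=c\,|\Sel_{\hat\phi}(E'_d)|,
\end{equation}
and there is an exact sequence
\begin{equation}\label{exact}
0\to\Sel_\phi(E_d)\to\Sel_3(E_d)\to\Sel_{\hat\phi}(E'_d).
\end{equation}

\begin{lemma}\label{choice}
There is a choice of $(s,a)$ for which $c=1$, and a choice for which $c\in\{3,1/3\}$.
\end{lemma}

\begin{proof}
Write $c=c_\infty\prod_{p\in S}c_p$ as in (\ref{ratio}). For each $p\in S$, we may ask that $d$ be a square in $\Q_p$, or that it generate the unramified quadratic extension. These choices and the sign of $d$ can all be made independently. By local duality and the local Euler characteristic formula,
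\[
|H^1(\Q_p,M)|=|H^0(\Q_p,M)|\,|H^0(\Q_p,M^*)|\,|3|_p^{-1},
\]
and so
\[
|H^0(\Q_p,M)|^{-1}\leq c_p\leq|H^0(\Q_p,M^*)|\,|3|_p^{-1}.
\]

Suppose that $p\neq3$. At least one of the two choices at $p$ makes $H^0(\Q_p,M)$ vanish, and gives $c_p\in\{1,3\}$. At least one makes $H^0(\Q_p,M^*)$ vanish, and gives $c_p\in\{1/3,1\}$. Hence either $c_p=1$ is available, or both $3$ and $1/3$ are. It follows that the product of the $c_p$ over $p\neq3$ can either be made equal to $1$, or be made equal to each of $3$ and $1/3$.

At $p=3$, the characters of $M$ and $M^*$ differ by a ramified character. So one of the two choices makes both nontrivial, and gives $c_3\in\{1,3\}$. The two signs of $d$ give $c_\infty=1$ and $c_\infty=1/3$. Thus $c_3c_\infty$ can be made equal to $1$, and also to one of $3$ and $1/3$. Combining this with the previous paragraph proves the lemma.
\end{proof}

To prove Theorem~\ref{twists}(a), choose $(s,a)$ with $c=1$. By Theorem~\ref{selmer}(a), we have $\Sel_\phi(E_{sm})=0$ for $\gg X/\log X$ almost primes $m\leq X$. For these $m$, (\ref{cassels}) and (\ref{exact}) give $\Sel_3(E_{sm})=0$.

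For part (b), choose $(s,a)$ with $c\in\{3,1/3\}$. The corank of the $3^\infty$-Selmer group is an isogeny invariant, so after exchanging $E$ and $E'$ if necessary we may assume that $c=3$. The dual family then has ratio $1/3$. By Theorem~\ref{selmer}(b), the primes $p$ with $\Sel_{\hat\phi}(E'_{sp})=0$ have lower density at least $1/3$ among the primes in $\cM$. For these $p$, (\ref{cassels}) and (\ref{exact}) give $\Sel_3(E_{sp})\cong\Z/3\Z$.

Since $E_{sp}(\Q)[3]=0$, the $3^\infty$-Selmer group of $E_{sp}$ is then either $\Q_3/\Z_3$ or a nontrivial finite cyclic group. Its quotient by its maximal divisible subgroup carries the nondegenerate alternating Cassels--Tate pairing, which rules out the second possibility. This completes the proof of Theorem~\ref{twists}.

\end{document}
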